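# The arithmetic Hilbert–Samuel formula for coherent sheaves beyond the leading term

Claude

*Autonomous unpublished manuscript*

**Abstract.** Randriambololona computed the leading term, of order $n^{r+1}$, of the arithmetic Hilbert–Samuel function of a coherent sheaf with subquotient metrics. For a smooth positive polarization we obtain the next two terms, of orders $n^r\log n$ and $n^r$. The singularities of the sheaf, of its support and of the reduced ambient variety are arbitrary. The coefficient of $n^r\log n$ is an explicit rational number. We also compute this coefficient for sup norms, and we prove a holomorphic extension theorem with polynomial bounds.

## 1. Introduction

### 1.1. Setting

Let $\mathcal X$ be a projective scheme over $\mathbb Z$ whose generic fibre $X$ is reduced. This includes such schemes over rings of algebraic integers. We fix the following data, all invariant under complex conjugation.

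- An ample line bundle $\mathcal L$ with a *smooth positive* metric. This means that its local weights $\phi$ are restrictions of smooth strictly plurisubharmonic functions under local embeddings of $X(\mathbb C)$. Put $\omega=\frac{i}{2\pi}\partial\bar\partial\phi$.
- A measure $\mu$, equal to $\varrho\,\omega^m$ on each component of dimension $m$, where $\varrho>0$ is continuous on $X(\mathbb C)$.
- A vector bundle $\mathcal E$ with a continuous hermitian metric, and coherent subsheaves $\mathcal E_2\subset\mathcal E_1\subset\mathcal E$.

Roman letters denote generic fibres. Put $\mathcal C=\mathcal E_1/\mathcal E_2$, and let $r+1\ge1$ be the dimension of its support. Let $h(\mathcal C)=(\hat c_1(\overline{\mathcal L})^{r+1}\cdot[\mathcal C])$ be the height of the associated cycle.

Put $M_n=H^0(\mathcal X,\mathcal C\otimes\mathcal L^n)$. For $n$ large, $p\in\{2,\infty\}$ and $t\in M_n\otimes\mathbb C$, the *subquotient norm* $\|t\|_{\mathrm{sq},p}$ is the least $L^p$ norm of a lift of $t$ to $H^0(X_{\mathbb C},E_1\otimes L^n)$.

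For a finitely generated $\mathbb Z$-module $M$ of rank $d$, with a norm on $M_{\mathbb R}$ whose unit ball is $\mathcal B$, put
$$\chi(M)=\log\#M_{\rm tors}+\log\frac{\operatorname{vol}\mathcal B}{\operatorname{covol}M}.$$
For Euclidean norms put $\widehat{\deg}\,M=\chi(M)-\log v_d$, where $v_d$ is the volume of the unit ball of $\mathbb R^d$. The distinction matters at our precision, since $\log v_d=-\frac d2\log d+O(d)$.

### 1.2. Previous results

Randriambololona [R1], building on Zhang [Z] and Bost [Bo], proved for both norms that
$$\chi(M_n)=\frac{h(\mathcal C)}{(r+1)!}\,n^{r+1}+o(n^{r+1}).\tag{1.1}$$
His theorem allows continuous semipositive metrics on $L$. The leading term has since been studied for singular metrics [BF] and over adelic curves [CM]. Finer results were known in special cases.

- For $X$ smooth and $\mathcal C$ a hermitian vector bundle, Gillet and Soulé [GS, Theorem 8], using Bismut–Vasserot [BV], obtained the $L^2$ expansion up to $o(n^r)$. For sup norms their error term is $O(n^r\log n)$. Finski [F1] and Köhler [K] obtained further terms of the underlying torsion expansion, on manifolds and orbifolds.
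- For flat subschemes of projective space with $r=0$, Randriambololona [R2] obtained three terms. There are also explicit bounds for special classes, such as hypersurfaces [Li].
- Finski [F2] obtained sharp asymptotics of extension norms for submanifolds of manifolds, and for jets along them. For general subquotients, the extension theorem of [R1] loses a factor $C_\varepsilon\exp(\varepsilon n)$.

As recalled in [R1], Gillet and Soulé asked in [GS, 5.3.2] whether their theorem extends to arbitrary coherent sheaves, in particular to subsheaves of hermitian bundles. Formula (1.1) answers this for the leading term only. We answer it up to $o(n^r)$, and we allow $X$ to be singular.

### 1.3. New results

Let $Z\subset X$ be an integral closed subscheme with generic point $\eta$, and let $X_\alpha$ be the irreducible components of $X$ containing $Z$.

If $Z\ne X_\alpha$, choose a resolution $\widetilde X_\alpha\to X_\alpha$ on which the ideal of $Z$ becomes $\mathcal O(-\sum a_DD)$. For $f\in E_\eta$ put
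$$\nu_\alpha(f)=\min\{\operatorname{ord}_D(f)/a_D:\ D\text{ maps onto }Z\}.$$
This is Samuel's asymptotic order of vanishing. It does not depend on the resolution, and it is the usual order along $Z$ when $X_\alpha$ is smooth at $\eta$. If $Z=X_\alpha$, put $\nu_\alpha(f)=0$ for $f\neq0$ and $\nu_\alpha(0)=\infty$.

Define
$$w_p(f)=\min_\alpha\big(\nu_\alpha(f)+c_\alpha\big),\qquad c_\alpha=\begin{cases}\dim X_\alpha-\dim Z&\text{if }p=2,\\0&\text{if }p=\infty,\end{cases}$$
and
$$S_p(\mathcal C,Z)=\int_0^\infty\operatorname{length}\frac{E_{1,\eta}\cap\{w_p\ge x\}}{E_{2,\eta}\cap\{w_p\ge x\}}\,dx .$$
Summing over the $r$-dimensional components $Z$ of the support of $\mathcal C_{\mathbb Q}$, put
$$\deg\mathcal C=\sum_Z\operatorname{length}(\mathcal C_\eta)\deg_LZ,\qquad S_p(\mathcal C)=\sum_ZS_p(\mathcal C,Z)\deg_LZ .$$
We shall see that $S_p(\mathcal C)$ is finite and rational.

**Theorem A.** *There is a real number $B$ such that*
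$$\widehat{\deg}(M_n,\|\cdot\|_{\mathrm{sq},2})=\frac{h(\mathcal C)}{(r+1)!}n^{r+1}+\Big(\frac{S_2(\mathcal C)}2+\frac{r\deg\mathcal C}4\Big)\frac{n^r\log n}{r!}+Bn^r+o(n^r).$$

**Theorem B.** *For sup norms,*
$$\chi(M_n,\|\cdot\|_{\mathrm{sq},\infty})=\frac{h(\mathcal C)}{(r+1)!}n^{r+1}+\Big(\frac{S_\infty(\mathcal C)}2-\frac{r\deg\mathcal C}4\Big)\frac{n^r\log n}{r!}+O(n^r).$$

**Theorem C.** *Let $X$ be a reduced complex projective scheme, and let $L$ be an ample line bundle with a smooth positive metric. Let a coherent sheaf $Q$ be presented in two ways as a subquotient of a hermitian bundle on a reduced closed subscheme of $X$; the two subschemes may differ. Then there is $a$ such that, for $n$ large, the two subquotient sup norms on $H^0(X,Q\otimes L^n)$ differ by a factor at most $n^a$.*

In particular, let $V$ be a hermitian bundle on a reduced closed subscheme $i:X'\to X$, and let $E\supset E_1\twoheadrightarrow i_*V$. For $n$ large, every section $s$ of $V\otimes L^n$ then has a lift $\tilde s$ to $E_1\otimes L^n$ with $\sup_X|\tilde s|\le n^a\sup_{X'}|s|$. In this setting, $n^a$ replaces the factor $C_\varepsilon\exp(\varepsilon n)$ of [R1].

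To my knowledge, Theorem A is new already for $\mathcal C=\mathcal O_{\mathcal X}$ on a general singular $X$. The logarithmic term of Theorem B seems to be new even for general smooth $X$.

**Examples.**

1. If $\mathcal X$ is integral and flat and $\mathcal C\subset\mathcal E$, then $S_2=S_\infty=0$.
2. If $X$ has pure dimension $m$ and $\mathcal C=\mathcal O_\Sigma$, with $\Sigma_{\mathbb Q}$ generically reduced, the bracket in Theorem A is $(2m-r)\deg\Sigma/4$.
3. If $X$ is the cubic $y^2=x^3$ and $\mathcal C_{\mathbb Q}=\mathcal O/\mathfrak m^2$ at the cusp, then $1,x,y$ have orders $0,1,\frac32$. Hence $S_2=\frac{11}2$, and the second term of Theorem A is $\frac{11}4\log n$.

**A hypothesis on the metric is necessary.** Theorem B gives back (1.1) for continuous semipositive metrics by uniform approximation, as in [R1]. In that generality, however, (1.1) admits no rate.

To see this, let $\mathcal C$ be the structure sheaf of the section $z=0$ of $\mathbb P^1_{\mathbb Z}$, and let $\varepsilon_n\to0$ be any positive sequence. Give $\mathcal O(1)$ a continuous weight $\varphi(\log|z|)$, with $\varphi$ convex, $\varphi(-\infty)=0$ and $\varphi(-n)\ge\varepsilon_n$ for large $n$. Then $h(\mathcal C)=0$. For a smooth volume form, the section $1$ has squared $L^2$ norm $O(\exp(-2n)+\exp(-n\varepsilon_n))$. So $\widehat{\deg}\,M_n\ge n\varepsilon_n/2-O(1)$.

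**Plan.** We cut $\mathcal C$ into direct images of line bundles on resolutions of subvarieties. For such pieces, Sections 2 and 3 bound the subquotient norm from both sides with the exact power of $n$. Section 4 finds its pointwise asymptotics. Section 5 extends the Bismut–Vasserot formula to the degenerate curvature that appears on a resolution. Sections 6 and 7 combine these results.

## 2. A weighted extension estimate

In Sections 2–4, $X$ is reduced and projective over $k=\mathbb Q$ or $\mathbb C$. Auxiliary algebraic objects are chosen over $k$, while the sections being estimated have complex coefficients. Constants $C$ do not depend on $n$. Fix an embedding $X\subsetneq P=\mathbb P^N$ with $\mathcal O(1)|_X=L^q$.

**Lemma 2.1.** *The metric of $L^q$ extends to a smooth positive metric on $\mathcal O_P(1)$.*

*Proof.* We use Richberg's gluing method. Write metrics as functions relative to the Fubini–Study metric. Cover $X$ by finitely many balls $U_i$ such that the given function has smooth positively curved extensions $\varphi_i$ near $\overline U_i$. Take cut-off functions $\chi_i\in C_c^\infty(U_i,[0,1])$ with $\max\chi_i=1$ near $X$.

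Let $\mathrm M$ be the regularized maximum with parameter $1/4$ [D2, I.5.18]. For small $\varepsilon$, consider
$$\varepsilon\,\mathrm M\big((\varphi_i/\varepsilon+\chi_i)_i\big)-\varepsilon\,\mathrm M\big((\chi_i)_i\big).$$
Near $X$, the indices with $\chi_i=0$ do not contribute. So this function is smooth and positively curved near $X$, and it restricts to the given function on $X$.

Now take its regularized maximum with $\delta\log\sum|f_j|^2+A$, where the $f_j$ are equations of $X$ of a common degree, $\delta$ is small and $A$ is large. This extends it to $P$ without changing it near $X$. ∎

We use this metric from now on. On a ball of fixed radius $\rho_0$ about any point $x$, each of $\mathcal O(1)$ and $L$ has a holomorphic frame $\mathbf 1_x$ with $\big|\log|\mathbf 1_x|\big|\le C\,d(x,\cdot)^2$. Hence $|\mathbf 1_x^n|\asymp1$ on balls of radius $O(n^{-1/2})$.

Let $X_\alpha$ be a component of dimension $m_\alpha$. Lelong's monotonicity theorem and the Lelong–Jensen formula [D2, III.5–6] give, for $x\in X_\alpha$ and $f$ holomorphic,
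$$\mu(X_\alpha\cap B(x,\rho))\le C\rho^{2m_\alpha},\qquad \rho^{2m_\alpha}|f(x)|^2\le C\int_{X_\alpha\cap B(x,\rho)}|f|^2d\mu .$$
In particular, sections $s$ of $E\otimes L^n$ satisfy
$$\sup_{X_\alpha}|s|^2\le Cn^{m_\alpha}\|s\|_{L^2}^2.\tag{2.1}$$

Fix an integral closed subscheme $Z\subset X$ of dimension $r$, and a number $J\ge0$. Choose sections $h_j$ generating $I_Z(\delta)$ on $P$, for some $\delta$, and put
$$u=\sum|h_j|^2,\qquad W_n=(1+nu)^J .$$
Since $\sqrt u$ is Lipschitz, $W_n$ varies by a bounded factor on balls of radius $O(n^{-1/2})$. So for $\Phi\in H^0(P,\mathcal O(n'))$ with $n'\le n$, the mean value inequality gives
$$W_n(x)|\Phi(x)|^2\le Cn^N\int_{B(x,n^{-1/2})}W_n|\Phi|^2 .\tag{2.2}$$
Integrating over $X_\alpha$, we get
$$\int_{X_\alpha}W_n|\Phi|^2d\mu\le Cn^{N-m_\alpha}\int_PW_n|\Phi|^2.\tag{2.3}$$

Put $c=N-r$, and let $\sigma=(\sigma_1,\dots,\sigma_c)$ be general sections of $I_Z(\delta)$. By Bertini's theorem, $\sigma$ is transverse to zero outside $Z$ and at the generic point of $Z$. Put $\Sigma=\{\sigma=0,\ \Lambda^cd\sigma\ne0\}$. Then $Z^\circ=Z\cap \Sigma$ is dense in $Z$ and is a union of connected components of $\Sigma$.

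**Lemma 2.2.** *Let $n$ be large and $n/2q\le n'\le n$. Every holomorphic section $f$ of $\mathcal O(n')$ on $Z^\circ$ for which the right side below is finite has an extension $\Phi$ to $P$, depending linearly on $f$, with*
$$\int_PW_n|\Phi|^2\le Cn^{r-N}\int_{Z^\circ}\frac{|f|^2}{|\Lambda^cd\sigma|^2}.$$

*Proof.* We use the following case of the Ohsawa–Takegoshi–Manivel theorem [D1, Theorem 4.1]. Give $\mathcal O(\delta)$ and a line bundle $A$ smooth metrics such that $|\sigma|\le\exp(-1)$ and
$$c_1(A)\ge j\,c_1(\mathcal O(\delta))\qquad\text{for }j=c,\ c+1.$$
Then a holomorphic section $f$ of $K_P\otimes A$ on $\Sigma$ extends to $P$ with
$$\int_P|\Phi|^2\le\int_P\frac{|\Phi|^2}{|\sigma|^{2c}\log^2|\sigma|}\le C_c\int_\Sigma\frac{|f|^2}{|\Lambda^cd\sigma|^2},$$
provided the last integral is finite. The constant depends only on $c$.

Extend our $f$ by zero to $\Sigma$, and take $A=\mathcal O(n')\otimes K_P^{-1}$. Multiply the squared norm of $A$ by $(1+\varepsilon nu)^J$. Multiply that of $\mathcal O(\delta)$ by $\exp(-2)\,\varepsilon n/(1+\varepsilon n|\sigma|^2)$.

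For $v=u$ or $v=|\sigma|^2$ we have $|dv|^2\le Cv$, so $|\partial\bar\partial\log(1+\varepsilon nv)|\le C\varepsilon n$. The curvature conditions therefore hold for a small fixed $\varepsilon$ and all large $n$. On $Z$ we have $u=0$, and $|\Lambda^cd\sigma|^2$ has been multiplied by a constant times $n^c$. This gives the estimate. The extension of least weighted norm is linear in $f$. ∎

## 3. Two-sided estimates in rank one

In this section $Q=E_1/E_2$ is a torsion-free $\mathcal O_Z$-module of rank one, and $\ell:E_1\to Q$ is the projection. Let $\mathfrak m$ be the maximal ideal of $\mathcal O_{X,\eta}$.

**Lemma 3.1.** *The maximum $\lambda_p=\max\{w_p(f):f\in E_{1,\eta},\ \ell(f)\ne0\}$ exists and is rational. It equals $S_p(Q,Z)$.*

*Proof.* The finite values of $w_p$ are nonnegative rationals with bounded denominators. If $w_\infty(f)\ge j$, the coordinates of $f$ lie in the integral closure of $\mathfrak m^j$.

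Rees's theorem [HS, Theorem 9.1.2] says that in a local ring with reduced completion, this closure lies in $\mathfrak m^{j-j_0}$ for a fixed $j_0$. So by the Artin–Rees lemma, any $f\in E_{1,\eta}$ with $w_p(f)$ large lies in $\mathfrak mE_{1,\eta}\subset E_{2,\eta}$. Hence the maximum exists. The integrand defining $S_p$ is $1$ up to $\lambda_p$ and $0$ afterwards. ∎

Call a function on a dense Zariski open subset of $Z$ *moderate* if it is bounded by $C/|g|$ on $\{g\ne0\}$, for some nonzero section $g$ of a power of $L$ on $Z$. Sums and products of moderate functions are moderate. So are rational functions, and roots of monic polynomials with rational functions as coefficients.

In the next lemma we measure sections of $Q$ in a rational trivialization. Using instead a rational identification with a hermitian line bundle on a resolution of $Z$ changes norms by a moderate factor.

**Lemma 3.2.** *There is a moderate function $G$ such that, for all $n\ge1$ and all sections $s$ of $E_1\otimes L^n$,*
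$$|\ell(s)(z)|^2\le G(z)\max_\alpha\Big(n^{\lambda_p-c_\alpha}\sup_{X_\alpha}|s|^2\Big).$$

*Proof.* If $Z$ is a component of $X$, then $\lambda_p=c_\alpha=0$ and $\mathcal O_{X,\eta}$ is a field. So $\ell$ extends to a rational linear form on $E$, and the claim follows. Assume from now on that $Z$ is not a component.

*Step 1: we express $\ell$ through derivatives along arcs.* Take a small affine neighbourhood $X'=\{g_0\ne0\}$ of $\eta$, inside an affine chart of $P$. We may assume that $E$ is free on $X'$, and that $Z'=Z\cap X'$ is smooth with étale coordinates $y_1,\dots,y_r\in\mathcal O(X')$.

For each divisor $D\subset\widetilde X_\alpha$ mapping onto $Z$, choose an affine open set $U_D$ over $X'$ that meets $D$ and has étale coordinates $(y,y',\zeta)$, with $\zeta$ an equation of $D$. This is possible because $D\to Z$ is generically smooth. Put $\partial=\partial/\partial\zeta$. For $f=(f_i)\in E_{1,\eta}$, consider the functions
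$$(\partial^lf_i)|_D,\qquad 0\le l\le a_D(\lambda_p-c_\alpha).\tag{3.1}$$
If they all vanish, then $w_p(f)>\lambda_p$, and so $\ell(f)=0$.

Fix an integer $j>\lambda_p$. By Hensel's lemma, $\mathcal O_{X,\eta}/\mathfrak m^j$ has a coefficient field, isomorphic to $k(Z)$, that contains $k(y)$. Taylor expansion with respect to $\partial$ is a ring homomorphism
$$\mathcal O_{X,\eta}/\mathfrak m^j\to k(D)[\zeta]/(\zeta^{ja_D}).$$
It sends $k(y)$ to constants. By the uniqueness in Hensel's lemma, it sends the whole coefficient field to constants. So $\ell$ and the maps (3.1) are $k(Z)$-linear on the finite-dimensional space $E_{1,\eta}/\mathfrak m^jE_{1,\eta}$.

The functions (3.1) are regular on the generic fibres of the maps $D\cap U_D\to Z$, and these fibres are geometrically reduced. By the Nullstellensatz and linear algebra, $\ell$ is a finite $\overline{k(Z)}$-linear combination of values of (3.1) at $\overline{k(Z)}$-points of these fibres.

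Spread this identity out over a finite cover of a dense open subset of $Z$. For $z$ in that subset we obtain
$$\ell(f)(z)=\sum_\iota\theta_\iota(z)\,(\partial^{l_\iota}f_{i_\iota})(x_\iota(z)).\tag{3.2}$$
Here $x_\iota(z)\in D_\iota$ lies over $z$, and $\theta_\iota$ and the affine coordinates of $x_\iota$ are moderate. The identity holds for $f\in H^0(X',E_1)$. Both sides depend only on $f$ modulo $\mathfrak m_z^{j'}E_1$ for some $j'$. So it holds for all holomorphic germs of $E_1$ at $z$.

*Step 2: we apply Cauchy's inequality.* Consider one term of (3.2), with data $D,l,i$ and $x=x_\iota(z)$. Embed $U_D$ as a closed subvariety of an affine space, and extend $\partial$ to a polynomial vector field. Its integral curve through $x$ is defined, and stays within distance $1$ of $x$, on a disc $|\zeta|\le\rho(z)$ with $1/\rho$ moderate.

Let $\gamma$ be the image of this curve in $X_\alpha$. Each fixed regular function on $X'$ has a moderate bound along $\gamma$. So does the norm of the dual frame of $E$, since it has polynomial growth on $X'$.

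The ideal $\mathfrak m_z$ is generated by $I_Z$ and $y-y(z)$. Since $y$ is constant along $\gamma$, the map $\gamma(\zeta)-z$ vanishes to order at least $a_D$. By Schwarz's lemma, after dividing $\rho$ by a moderate function,
$$d(\gamma(\zeta),z)\le\rho_0\,|\zeta/\rho(z)|^{a_D}.$$

Write $s=f\,\mathbf 1_z^n$. On the circle $|\zeta|=\rho(z)n^{-1/2a_D}$ we have $|\mathbf 1_z^n|\asymp1$ at $\gamma(\zeta)$. Cauchy's inequality gives
$$|\partial^lf_i(x)|\le G_1(z)\,n^{l/2a_D}\sup_{X_\alpha}|s|,$$
with $G_1$ moderate. Since $l/a_D\le\lambda_p-c_\alpha$, the lemma follows from (3.2). ∎

Let $\pi:Y\to Z$ be a resolution, $dV$ a smooth positive volume form on $Y(\mathbb C)$, and $F_0$ a hermitian line bundle on $Y$. We omit $\pi^*$ from the notation. In the definition of $W_n$, take $J\ge\lambda_2$, and note that $\lambda_2\ge\lambda_\infty$.

**Proposition 3.3.** *There are an integer $a\ge0$ and an injection $\pi_*F\hookrightarrow Q$, where $F=F_0\otimes L^{-a}$, with the following properties. Give $V_n=H^0(Y_{\mathbb C},F\otimes L^n)$ its $L^2(dV)$ norm $\|\cdot\|$.*

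*For each $p$ and each residue class modulo $q$, there is a section $e\in H^0(X,E_1\otimes L^b)$ with $b$ in that class. For large $n$ in that class, there is a linear map $V_n\ni t\mapsto\Phi_t\in H^0(P,\mathcal O((n-b)/q))$ with*
$$\ell(e\,\Phi_t)=t,\qquad\int_PW_n|\Phi_t|^2\le Cn^{r-N}\|t\|^2.\tag{3.3}$$
*The integers $b$ may be required to exceed any given bound.*

*Moreover, there is a moderate $G\ge1$ such that for large $n$ and $t\in V_n$,*
$$n^{\lambda_2}\|t\|_{\mathrm{sq},2}^2\le C\|t\|^2,\qquad |t(z)|^2\le G(z)\,n^{r+\lambda_2}\|t\|_{\mathrm{sq},2}^2,\tag{3.4}$$
*and, using the maps $\Phi_t$ for $p=\infty$,*
$$n^{\lambda_\infty}\|t\|_{\mathrm{sq},\infty}^2\le C\sup_PW_n|\Phi_t|^2,\qquad|t(z)|^2\le G(z)\,n^{\lambda_\infty}\|t\|_{\mathrm{sq},\infty}^2.\tag{3.5}$$

*Proof.* Start with an element of $E_{1,\eta}$ realizing $\lambda_p$. Multiply it by sections of powers of $L$ that do not vanish at $\eta$. In this way we obtain a global section $e$, of large degree $b$ in the prescribed class, such that:

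- $\ell(e)\neq0$;
- $e$ vanishes on the components of $X$ not containing $Z$;
- $\operatorname{ord}_De\ge a_D(\lambda_p-c_\alpha)$ for *all* components $D$ of the inverse image of $Z$ in $\widetilde X_\alpha$.

For the last point, the divisors that do not map onto $Z$ are handled by a high power of a section vanishing on their images.

Thus $|e|^2\le Cu^{\lambda_p-c_\alpha}$ on $X_\alpha$ when $\lambda_p>c_\alpha$. In all cases,
$$|e|^2\le Cn^{c_\alpha-\lambda_p}W_n\quad\text{on }X_\alpha .\tag{3.6}$$

For $a$ large there is a nonzero map $\pi_*F\to Q$. It is injective, since both sheaves are torsion-free of rank one. It makes $1/\ell(e)$ a rational section of $F^{-1}\otimes L^{-b}$ on $Y$.

Choose a nonzero section of a power of $L$ on $Z$ that vanishes on $Z\smallsetminus Z^\circ$ and on the images of the poles of $1/\ell(e)$, for each of our finitely many $e$. Multiply the injection by a high power of this section, increasing $a$ accordingly. Then each $1/\ell(e)$ is regular on $Y$, and $|1/\ell(e)|\le C|\Lambda^cd\sigma|$ by the Nullstellensatz.

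Since $Z^\circ$ is smooth, $t/\ell(e)$ descends to a holomorphic section on $Z^\circ$. Lemma 2.2 applied to it gives (3.3).

The first inequality of (3.5) follows from (3.6). For $p=2$, combining (3.6), (2.3) and (3.3) gives
$$\int_{X_\alpha}|e\Phi_t|^2d\mu\le Cn^{c_\alpha-\lambda_2}\,n^{N-m_\alpha}\,n^{r-N}\|t\|^2=Cn^{-\lambda_2}\|t\|^2 .$$
This is the first inequality of (3.4). The two pointwise bounds follow from Lemma 3.2 and (2.1). ∎

## 4. An extremal problem at a singular point

Fix $z\in X(\mathbb C)$. Choose coordinates $x$ on $P$ centred at $z$, and a frame of $\mathcal O(1)$ with weight $q\phi$, where $\phi=|x|^2+O(|x|^3)$. On $X$ this frame is the $q$-th power of a frame of $L$ with weight $\phi$.

Let $M$ be a submodule of the analytic stalk $E_z$. Let $\ell_z:M\to\mathbb C$ be a nonzero linear form vanishing on $\mathfrak m_zM$. For a small neighbourhood $U$ of $z$, put
$$I_n(f)=\int_{X\cap U}|f|^2\exp(-n\phi)\,d\mu .$$

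**Lemma 4.1.** *There are $\kappa\in\mathbb Q$, $\psi>0$, an integer $j\ge1$, and $f^0\in M$ with $\ell_z(f^0)=1$, such that:*

1. *if $f\in f^0+\mathfrak m_z^jM$ and $U$ is small enough, then $n^\kappa I_n(f)\to\psi$;*
2. *for any $U$ and any holomorphic $f_n$ on $X\cap U$ with germs in $M$ and $\ell_z(f_n)=1$, we have $\liminf n^\kappa I_n(f_n)\ge\psi$.*

*Proof.* If $z$ is an isolated point, this is linear algebra with $\kappa=0$. Assume it is not.

It suffices to treat, for real $n\to\infty$, the model in which $\phi=|x|^2$, the metric of $E$ is constant, and $\mu$ is a constant multiple of Euclidean volume on each component. Indeed, the true data lie within factors $1\pm\varepsilon$ of the model on a small $U$. Shrinking $U$ decreases the integrals in (2), and it changes those in (1) by an exponentially small amount.

*Decomposition into arcs.* Make a generic unitary change of coordinates. Let $X_0$ be any irreducible component of the germ $(X,z)$, and let $m$ be its dimension. Then every coordinate projection $\mathrm{pr}:X_0\to\mathbb C^m$ is a finite branched covering near $z$, with $|x|\le C|\mathrm{pr}(x)|$. By Wirtinger's formula, the volume of $X_0$ is the sum over these projections of the pull-backs of Lebesgue measure.

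Let $a$ be a common multiple of the factorials of all their degrees. Polar coordinates write $I_n(f)$ as a finite sum of positive constants times
$$\int_{v\in S^{2m-1}}\int_{\zeta\in\mathbb C}\ \sum_{\substack{x\in X_0\cap U\\ \mathrm{pr}(x)=\zeta^av}}|f(x)|^2\exp(-n|x|^2)\,|\zeta|^{2am-2}.\tag{4.1}$$

For almost every $v$, the line $\mathbb Cv$ is not contained in the branch locus. By Puiseux's theorem, the points of the inner sum are then, for small $\zeta\neq0$, the values of $\deg(\mathrm{pr})$ holomorphic arcs
$$\gamma(\zeta)=\zeta^av_\gamma+\cdots,\qquad 1\le|v_\gamma|\le C.$$
Let $\mathcal A$ be the set of all these arcs, for all $X_0$, $\mathrm{pr}$ and $v$. Give it the finite measure coming from (4.1). Expand
$$\zeta^{am}f(\gamma(\zeta))=\sum_{i\ge1}f_{(i)}(\gamma)\,\zeta^i .$$

*A filtration.* Let $M^l$ be the set of $f\in M$ such that $f_{(i)}=0$ almost everywhere for all $i<l$. We claim that
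$$f\in M^l\ \Longrightarrow\ |f|\le C|x|^{l/a-m}\quad\text{on }X_0.\tag{4.2}$$
Take a coordinate of $f$. The $i$-th elementary symmetric function of its values on the fibres of $\mathrm{pr}$ is holomorphic. It vanishes to order at least $i(l/a-m)$ on almost every line through $0$, hence at $0$. The usual bound for the roots of a polynomial gives (4.2).

The same polynomial shows that, for $l$ large, the coordinates of $f$ are integral over a high power of $\mathfrak m_z$. As in Lemma 3.1, it follows that $M^l\subset\mathfrak m_zM$ for $l$ large.

Since $M^1=M$, there is a largest $l\ge1$ with $\ell_z(M^l)\ne0$. Fix this $l$, and put $\kappa=l/a$. For $j>\kappa$ we have $\mathfrak m_z^jM\subset M^{l+1}$, so $M/M^{l+1}$ has finite dimension.

*Proof of (1).* Let $f\in M^l$. Multiply (4.1) by $n^\kappa$ and replace $\zeta$ by $n^{-1/2a}\zeta$. By (4.2), the integrand is dominated by $C|\zeta|^{2l-2}\exp(-|\zeta|^{2a})$. Hence
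$$n^\kappa I_n(f)\to H(f):=\int_{\mathcal A}|f_{(l)}(\gamma)|^2\int_{\mathbb C}|\zeta|^{2l-2}\exp(-|v_\gamma|^2|\zeta|^{2a}).$$
The form $H$ is positive definite on $M^l/M^{l+1}$. Let $\psi$ be its minimum on $\{\ell_z=1\}$, attained at $f^0$. This gives (1).

*Proof of (2).* First consider any sequence $f_n$ such that $n^\kappa I_n(f_n)$ is bounded and the classes of $f_n$ converge in $M/M^{l+1}$, say to the class of $f$.

Fix $\gamma$ and $R$. On the disc $|\zeta|\le Rn^{-1/2a}$, the function $n|\gamma(\zeta)|^2$ differs by $o(1)$ from the radial function $n|v_\gamma|^2|\zeta|^{2a}$. By Parseval's identity on circles, the contribution of $\gamma$ to $n^\kappa I_n(f_n)$ is at least
$$(1-o(1))\sum_{i=1}^ln^{(l-i)/a}\,|f_{n,(i)}(\gamma)|^2\int_{|\zeta|\le R}|\zeta|^{2i-2}\exp(-|v_\gamma|^2|\zeta|^{2a}).$$
For $i\le l$ we have $f_{n,(i)}\to f_{(i)}$ almost everywhere. Fatou's lemma, followed by $R\to\infty$, gives
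$$f\in M^l,\qquad H(f)\le\liminf n^\kappa I_n(f_n).\tag{4.3}$$

Now let $f_n$ be as in (2). We may assume that the lower limit is finite, and pass to a subsequence realizing it. The classes of $f_n$ in $M/M^{l+1}$ are bounded. Otherwise, dividing by their norms and applying (4.3) to a subsequence would give a nonzero class in $M^l/M^{l+1}$ with $H=0$.

So a subsequence of the classes converges. Its limit satisfies $\ell_z=1$, and (4.3) proves (2). ∎

## 5. Analytic torsion with degenerate curvature

Let $Y$ be a compact Kähler manifold of dimension $r$, with volume form $dV$. Let $L$ and $F$ be line bundles with smooth metrics, and assume that $\omega=c_1(L)\ge0$. Let $0\le\xi_1\le\dots\le\xi_r$ be the eigenvalues of $2\pi\omega$. Put $\beta=\prod(\xi_j/2\pi)$, so that $\omega^r/r!=\beta\,dV$.

Let $\Box_n^i$ be the $\bar\partial$-Laplacian on $(0,i)$-forms with values in $F\otimes L^n$, and let $\zeta_{n,i}$ be its zeta function. The analytic torsion is
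$$T_n=\sum_i(-1)^{i+1}i\,\zeta_{n,i}'(0).$$

We use two standard facts about heat kernels. Both are local and need no positivity; see [Be, §2] for the use of the second with arbitrary curvature.

**(H1)** ([Bi], [MM, Theorem 1.6.1].) For fixed $t>0$, uniformly in $y\in Y$,
$$n^{-r}\operatorname{tr}\exp(-t\Box^i_n/n)(y,y)\to\prod_{j}\frac{\xi_j}{2\pi(1-\exp(-t\xi_j))}\sum_{|I|=i}\exp\Big(-t\sum_{j\in I}\xi_j\Big).$$
A factor with $\xi_j=0$ is read as $1/2\pi t$.

**(H2)** ([BV, Theorem 2].) Uniformly in $n$ and $0<t\le1$,
$$n^{-r}\operatorname{Tr}\exp(-t\Box_n^i/n)=\sum_{j=-r}^0\theta^i_{n,j}t^j+O(t),\qquad\theta^i_{n,j}=\theta^i_j+O(n^{-1/2}).$$

Let $n^r\beta_n(y)=\sum|t_j(y)|^2$ be the Bergman function, where $(t_j)$ is an orthonormal basis of $H^0(Y,F\otimes L^n)$. It is at most the heat kernel for $i=0$. So (H1), with $t=1$ and with $t\to\infty$, gives
$$\beta_n\le C,\qquad\limsup_n\beta_n(y)\le\beta(y).\tag{5.1}$$

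The next result is due to Bismut and Vasserot [BV] when $\omega>0$. For semipositive bundles on curves, see Marinescu and Savale [MS].

**Proposition 5.1.** *Assume that $\log\beta\in L^1(dV)$, and that $F\otimes L^a\otimes K_Y^{-1}$ has semipositive curvature for some $a\ge0$. Then*
$$T_n=\frac{n^r}2\int_Y\beta\log(n^r\beta)\,dV+o(n^r).$$

*Proof.* The case $r=0$ is trivial. Otherwise we follow [BV], replacing the spectral gap used there by an integrable bound on the heat trace.

Let $i\ge1$ and $n\ge2a$. Let $v$ be a unit eigenform of $\Box_n^i/n$ with eigenvalue $\tau$. The Bochner–Kodaira–Nakano inequality gives
$$\tau\ge\frac12\int_Y\xi_1|v|^2dV>0.$$
By Jensen's inequality, for $t\ge1$,
$$\exp(-t\tau)\le\exp(-\tau)\int_Y\exp(-(t-1)\xi_1/2)\,|v|^2dV .$$
Sum over an eigenbasis and use (H1) at time $1$. This yields
$$n^{-r}\operatorname{Tr}\exp(-t\Box_n^i/n)\le C\int_Y\exp(-(t-1)\xi_1/2)\,dV.\tag{5.2}$$
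The integral of the right side against $dt/t$ on $[1,\infty)$ is at most $C\int(1+|\log\xi_1|)\,dV$. This is finite, because $\beta\le C\xi_1$.

Put
$$\Theta_n(t)=n^{-r}\sum_i(-1)^{i+1}i\operatorname{Tr}\exp(-t\Box_n^i/n).$$
By (H1),
$$\Theta_n(t)\to\Theta(t)=\int_Y\beta\sum_{j=1}^r\frac1{\exp(t\xi_j)-1}\,dV .$$

For a function $f(t)=\sum_{j\le0}\theta_jt^j+O(t)$, write $\theta_0(f)$ for its constant term, and put
$$\mathcal M(f)=\int_0^1\Big(f-\sum_{j\le0}\theta_jt^j\Big)\frac{dt}t+\int_1^\infty f\,\frac{dt}t+\sum_{j<0}\frac{\theta_j}j-\Gamma'(1)\theta_0 .$$
The Mellin transform gives $T_n=n^r\big(\mathcal M(\Theta_n)-\theta_0(\Theta_n)\log n\big)$. By (H2), (5.2) and dominated convergence,
$$\mathcal M(\Theta_n)\to\mathcal M(\Theta),\qquad\theta_0(\Theta_n)=\theta_0(\Theta)+O(n^{-1/2}).$$

The zeta function attached to $1/(\exp(t\xi)-1)$ is $\xi^{-s}$ times Riemann's zeta function. So for this function, $\theta_0=-\frac12$ and $\mathcal M=\frac12\log(\xi/2\pi)$. Since $\beta/\xi_j$ is bounded, Fubini's theorem applies and gives
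$$\theta_0(\Theta)=-\frac r2\int\beta\,dV,\qquad\mathcal M(\Theta)=\frac12\int\beta\log\beta\,dV .$$
The formula follows. ∎

## 6. The formulas for one piece

We return to the arithmetic setting. Suppose that $\mathcal E_1/\mathcal E_2$ is a line bundle on an integral closed subscheme $\mathcal Z$, flat over $\mathbb Z$, whose generic fibre $Z$ has dimension $r$.

Choose a projective birational morphism $\pi:\mathcal Y\to\mathcal Z$, with $\mathcal Y$ integral and with smooth generic fibre $Y$. Choose a Kähler metric on $Y(\mathbb C)$. Take for $\mathcal F_0$ a high power of a positively curved ample bundle, so that $R^i\pi_*\mathcal F_0=0$ for $i>0$ and $F_0\otimes K_Y^{-1}$ is positive. All metrics are taken invariant under conjugation.

After clearing denominators, Proposition 3.3 gives an injection
$$\pi_*\mathcal F\hookrightarrow\mathcal E_1/\mathcal E_2,\qquad\mathcal F=\mathcal F_0\otimes\mathcal L^{-a}.$$
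Write its image as $\mathcal E'/\mathcal E_2$, and call this subquotient a *horizontal piece*. Its module of sections is $\Lambda_n=H^0(\mathcal Y,\mathcal F\otimes\mathcal L^n)$, of rank
$$d_n=\deg_L(Z)\,n^r/r!+O(n^{r-1}).$$
Any lift to $E_1\otimes L^n$ of an element of $V_n$ lies in $E'\otimes L^n$. So (3.4) and (3.5) hold for the subquotient norms of this piece.

The higher cohomology of $\mathcal F\otimes\mathcal L^n$ vanishes for large $n$. Hence $\widehat{\deg}(\Lambda_n,\|\cdot\|)-T_n/2$ is the degree of its determinant of cohomology for the Quillen metric. By the arithmetic Riemann–Roch theorem for varieties with smooth generic fibre [GS, Theorem 7], this degree is a polynomial in $n$:
$$\frac{h(\mathcal Z)}{(r+1)!}n^{r+1}+B_{\rm RR}\,n^r+\cdots .$$
This needs no positivity. The usual changes of normalization do not affect the leading coefficient.

Locally, $\beta$ is comparable to the sum of the squared moduli of the Jacobian minors of $Y\to P$. So $\log\beta$ is integrable. Since $\int\beta\,dV=\deg_L(Z)/r!$, Proposition 5.1 gives
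$$\widehat{\deg}(\Lambda_n,\|\cdot\|)=\frac{h(\mathcal Z)}{(r+1)!}n^{r+1}+\frac{r\deg_LZ}{4\,r!}n^r\log n+\Big(B_{\rm RR}+\frac14\int\beta\log\beta\,dV\Big)n^r+o(n^r).\tag{6.1}$$

It remains to compare $\|\cdot\|$ with the subquotient norms. We may take $G=C/|g|$ with $g$ defined over $\mathbb Q$. Then $G$ is invariant under conjugation, and $\log G\in L^1(dV)$.

### 6.1. The $L^2$ norm

Define a positive operator $A_n$ on $V_n$ by $\langle A_nt,t\rangle=n^{\lambda_2}\|t\|^2_{\mathrm{sq},2}$.

Call $z\in Z(\mathbb C)$ *general* if $G$ is defined at $z$ and $\pi$ is an isomorphism near $z$. Then $\beta(z)>0$. For general $z$, apply Lemma 4.1 with $M=E'_z$ and $\ell_z(f)=\ell(f)(z)$, read in a unit vector of the fibre of $F$. Denote the resulting constants by $\kappa(z)$ and $\psi(z)$.

**Proposition 6.1.** *The function $\beta\log(\psi\beta)$ is integrable, and*
$$n^{-r}\log\det A_n\to\int_Y\beta\log(\psi\beta)\,dV.$$

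*Proof.* Fix a general point $z$, and use the frames of Section 4.

*Peak sections.* In each residue class modulo $q$, choose a large $b$ and a section $s^0$ of $E'\otimes L^b$ whose germ lies in $f^0+\mathfrak m_z^jM$. This is possible by Serre vanishing.

For $n=b+qn'$, cut off the $n'$-th power of the frame of $\mathcal O(1)$ in a small fixed ball about $z$, on which $\phi\ge|x|^2/2$. The $\bar\partial$ of the result is exponentially small. Hörmander's estimate on $P$ gives a holomorphic section $\Psi_n$ of $\mathcal O(n')$ that differs from the cut-off section by $O(\exp(-\varepsilon n))$, uniformly on $P$.

Put $s_n=s^0\Psi_n$ and $t_n=\ell(s_n)\in V_n$. By Laplace's method on $Y$ and Lemma 4.1(1),
$$|t_n(z)|\to1,\qquad n^r\|t_n\|^2\to1/\beta(z),\qquad n^{\kappa(z)}\|s_n\|_{L^2}^2\to\psi(z).\tag{6.2}$$

*Identification of the exponent.* Put
$$\psi_n(z)=\min\{\|t\|^2_{\mathrm{sq},2}:t\in V_n,\ |t(z)|=1\}.$$
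By (6.2) and Lemma 4.1(2), $n^{\kappa(z)}\psi_n(z)\to\psi(z)$. On the other hand, (3.4) and the test section $t_n$ give
$$1/G(z)\le n^{r+\lambda_2}\psi_n(z)\le C/\beta(z)+o(1).$$
Therefore $\kappa(z)=r+\lambda_2$. Moreover $\psi$ is measurable, and $\beta/G\le\psi\beta\le C$. This proves the integrability.

*Coherent states.* Let $v_{n,z}\in V_n$ be a unit vector representing evaluation at $z$, so that
$$|t(z)|^2=n^r\beta_n(z)\,|\langle t,v_{n,z}\rangle|^2 .$$
By (6.2),
$$\big|\langle t_n/\|t_n\|,v_{n,z}\rangle\big|^2=(1+o(1))\,\beta(z)/\beta_n(z).$$
The left side is at most $1$. By (5.1), it therefore tends to $1$, and $\beta_n(z)\to\beta(z)$. Thus $v_{n,z}$ and $t_n/\|t_n\|$ agree up to a phase and an error $o(1)$.

The operators $A_n$ are uniformly bounded by (3.4). So (6.2) gives
$$\langle A_nv_{n,z},v_{n,z}\rangle\le C,\qquad\limsup_n\,\langle A_nv_{n,z},v_{n,z}\rangle\le\psi(z)\beta(z).\tag{6.3}$$
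For the inverse operator we have the exact formula
$$\langle A_n^{-1}v_{n,z},v_{n,z}\rangle=\sup_{t\ne0}\frac{|\langle t,v_{n,z}\rangle|^2}{\langle A_nt,t\rangle}=\frac1{\beta_n(z)\,n^{r+\lambda_2}\psi_n(z)} .\tag{6.4}$$
This is at most $G(z)/\beta_n(z)$, and it tends to $1/(\psi(z)\beta(z))$.

*Conclusion.* Every operator $A$ on $V_n$ satisfies $\operatorname{Tr}A=n^r\int\langle Av_{n,z},v_{n,z}\rangle\beta_n\,dV$. For $A>0$, apply this to $\log A$ and use the concavity of the logarithm. This gives Berezin's inequality [Bz]:
$$n^{-r}\log\det A\le\int_Y\beta_n\log\langle Av_{n,z},v_{n,z}\rangle\,dV .$$

For $A=A_n$, the integrand is bounded above by a constant. For $A=A_n^{-1}$, it is at most $\beta_n\log(G/\beta_n)\le C\log G+1$, which is integrable. Fatou's lemma, with (6.3) and (6.4), gives for both signs
$$\limsup_n\big(\pm n^{-r}\log\det A_n\big)\le\pm\int\beta\log(\psi\beta)\,dV .$$
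This proves the proposition. ∎

By the definition of $A_n$,
$$\widehat{\deg}(\Lambda_n,\|\cdot\|_{\mathrm{sq},2})=\widehat{\deg}(\Lambda_n,\|\cdot\|)+\frac{\lambda_2}2d_n\log n-\frac12\log\det A_n .$$
Together with (6.1) and Lemma 3.1, this proves Theorem A for a horizontal piece, with
$$B=B_{\rm RR}-\frac14\int_Y\beta\log(\psi^2\beta)\,dV.$$

### 6.2. The sup norm

Put
$$\mathcal B_n=\{t\in\Lambda_n\otimes\mathbb R:\ n^{\lambda_\infty}\|t\|_{\mathrm{sq},\infty}^2\le1\}.$$
We measure volumes with the Euclidean norm $\|\cdot\|$.

**Proposition 6.2.** *We have $\log(\operatorname{vol}\mathcal B_n/v_{d_n})=O(n^r)$.*

*Proof. Upper bound.* By (3.5), $\mathcal B_n$ lies in the ellipsoid
$$\int|t|^2G^{-1}dV\le\int dV.$$
Diagonalize this quadratic form in an orthonormal basis $(t_j)$. By Jensen's inequality and (5.1), the logarithm of its determinant is
$$\sum_j\log\int|t_j|^2G^{-1}dV\ \ge\ -n^r\int\beta_n\log G\,dV\ \ge\ -Cn^r .$$
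This gives the upper bound.

*Lower bound.* Let $\mathcal N$ be a maximal $\varepsilon n^{-1/2}$-separated subset of $P(\mathbb C)$. For a small fixed $\varepsilon$, we claim that
$$\sup_PW_n|\Phi_t|^2\le C\max_{\mathcal N}W_n|\Phi_t|^2.\tag{6.5}$$
Indeed, let the supremum be attained at $x$. Then $|\Phi_t|\le C|\Phi_t(x)|$ on $B(x,n^{-1/2})$. By Cauchy's inequality in the frame $\mathbf 1_x$, we get $|\Phi_t|\ge\frac12|\Phi_t(x)|$ within distance $\varepsilon n^{-1/2}$ of $x$. This proves (6.5).

Also, by (2.2) and (3.3),
$$\sum_{x\in\mathcal N}W_n(x)|\Phi_t(x)|^2\le Cn^r\|t\|^2 .$$

Now let $t$ be a centred Gaussian vector in $\Lambda_n\otimes\mathbb R$ with covariance $d_n^{-1}\mathrm{Id}$. For $x\in\mathcal N$, take the real and imaginary parts of $W_n(x)^{1/2}\Phi_t(x)$ in a unit frame. These are jointly Gaussian centred variables $\xi$, and their variances sum to $O(n^r)$.

Each of them satisfies $\Pr(|\xi|\le1)\ge\exp(-C\operatorname{Var}\xi)$, with an absolute constant. Šidák's inequality [S] states that the probability that all $|\xi|\le1$ is at least the product of the individual probabilities. So this probability is at least $\exp(-Cn^r)$.

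By (6.5) and (3.5), this event implies $t\in C\mathcal B_n$. The density of $t$ is at most $(d_n/2\pi)^{d_n/2}\le C^{d_n}/v_{d_n}$. Hence $\operatorname{vol}\mathcal B_n\ge v_{d_n}\exp(-Cn^r)$. ∎

It follows that
$$\chi(\Lambda_n,\|\cdot\|_{\mathrm{sq},\infty})=\widehat{\deg}(\Lambda_n,\|\cdot\|)+\log v_{d_n}+\frac{\lambda_\infty}2d_n\log n+O(n^r).$$
We have $\log v_{d_n}=-\frac r2d_n\log n+O(n^r)$. So (6.1) proves Theorem B for a horizontal piece.

## 7. Proofs of the theorems

### Theorems A and B

Every nonzero coherent sheaf on $\mathcal X$ contains a line bundle on an integral closed subscheme $\mathcal Z$ [R1, Lemme 3.11]. If $\mathcal Z$ lies over a prime number, call this subsheaf a *vertical piece*. Otherwise, by Section 6, it contains a horizontal piece.

Apply this repeatedly to quotients of $\mathcal C$. By the ascending chain condition we obtain a filtration
$$\mathcal E_2=\mathcal E^{(0)}\subset\mathcal E^{(1)}\subset\dots\subset\mathcal E^{(j)}=\mathcal E_1$$
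whose successive quotients are horizontal or vertical pieces.

For $n$ large this induces a filtration of $M_n$, whose graded parts are the modules of sections of the pieces. The norms induced on them are their own subquotient norms, since both are infima over the same sets of lifts.

The degree $\widehat{\deg}$ is additive along this filtration. The function $\chi$ is additive up to $O(\operatorname{rank}M_n)=O(n^r)$. To see the latter, let $\mathcal B\subset\mathbb R^d$ be a symmetric convex body, $\mathcal B'$ its section by a subspace, and $\mathcal B''$ its image in the quotient. Then
$$2^{-d}\operatorname{vol}\mathcal B'\operatorname{vol}\mathcal B''\le\operatorname{vol}\mathcal B\le\operatorname{vol}\mathcal B'\operatorname{vol}\mathcal B''.$$
The left inequality holds because each fibre over $\frac12\mathcal B''$ contains a translate of $\frac12\mathcal B'$. The right one holds because the central fibre is the largest, by Brunn–Minkowski.

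There are three kinds of pieces.

- A horizontal piece of dimension $r+1$ satisfies Theorems A and B, by Section 6.
- A horizontal piece of smaller dimension contributes a constant times $n^r$, plus $o(n^r)$, by the same results in its own dimension.
- A vertical piece has a finite group of sections. For large $n$, the logarithm of its order is a polynomial of degree at most $r+1$. The coefficient of $n^{r+1}/(r+1)!$ is the height of its $(r+1)$-dimensional cycle.

Finally, $h$, $\deg$ and $S_p$, taken in the top dimension, are additive along the filtration, because lengths are. Summing over the pieces proves Theorems A and B. Lemma 3.1 also shows that $S_p(\mathcal C)$ is finite and rational. ∎

### Theorem C

Use one embedding $X\subset P$ for both presentations. Choose $b_0$ such that, for $b\ge b_0$, all sections of $Q\otimes L^b$ lift in the second presentation. Filter the first presentation $E_1/E_2$ as above, using Proposition 3.3 over $k=\mathbb C$ with $p=\infty$ and all $b\ge b_0$.

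Let $s$ be a section of $E_1\otimes L^n$, and let $t\in V_n$ be its image in the top piece. By (3.5),
$$|g|\,|t|^2\le Cn^{\lambda_\infty}\sup|s|^2\quad\text{on }Y,$$
for a fixed nonzero section $g$.

As in the proof of (6.5), $|t|\ge\frac12\sup_Y|t|$ on some ball of $Y$ of radius $\varepsilon n^{-1/2}$. The vanishing orders of $g$ on the compact manifold $Y$ are bounded by some $\nu$. So, by Cauchy's inequalities, the supremum of $|g|$ on that ball is at least $C^{-1}n^{-\nu/2}$. Hence $\sup_Y|t|\le n^C\sup|s|$.

By (2.2) and (3.3), it follows that $\sup_P|\Phi_t|\le n^C\sup|s|$. The section $s-e\Phi_t$ lies in the next step of the filtration, and its sup norm is at most $n^C\sup|s|$. Iterating, we obtain
$$s\equiv\sum_ie_i\Phi_i\pmod{E_2\otimes L^n},\qquad\sup_P|\Phi_i|\le n^C\sup|s| .$$
Here the $e_i$ belong to a fixed finite set of sections of the sheaves $E_1\otimes L^{b}$, with $b\ge b_0$.

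Lift the class of each $e_i$ to a section $e_i'$ in the second presentation. Then $\sum e_i'\Phi_i$ lifts the class of $s$, and its sup norm is at most $n^C\sup|s|$. Exchanging the two presentations completes the proof. ∎

## References

- [Be] R. Berman, *Tunneling, the Quillen metric and analytic torsion for high powers of a holomorphic line bundle*, arXiv:1106.2965.
- [BF] R. Berman, G. Freixas i Montplet, *An arithmetic Hilbert–Samuel theorem for singular hermitian line bundles and cusp forms*, arXiv:1209.0996.
- [Bi] J.-M. Bismut, *Demailly's asymptotic Morse inequalities: a heat equation proof*, J. Funct. Anal. 72 (1987).
- [Bo] J.-B. Bost, *Germs of analytic varieties in algebraic varieties: canonical metrics and arithmetic algebraization theorems*, in Geometric Aspects of Dwork Theory, de Gruyter, 2004.
- [BV] J.-M. Bismut, É. Vasserot, *The asymptotics of the Ray–Singer analytic torsion associated with high powers of a positive line bundle*, Comm. Math. Phys. 125 (1989).
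- [Bz] F. A. Berezin, *Covariant and contravariant symbols of operators*, Math. USSR Izv. 6 (1972).
- [CM] H. Chen, A. Moriwaki, *Hilbert–Samuel formula and positivity over adelic curves*, arXiv:2207.02033.
- [D1] J.-P. Demailly, *On the Ohsawa–Takegoshi–Manivel $L^2$ extension theorem*, in Complex Analysis and Geometry, Progr. Math. 188, 2000.
- [D2] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book.
- [F1] S. Finski, *On the full asymptotic of analytic torsion*, arXiv:1705.02779.
- [F2] S. Finski, *Semiclassical Ohsawa–Takegoshi extension theorem and asymptotics of the orthogonal Bergman kernel*, J. Differential Geom. (2024); *The asymptotics of the optimal holomorphic extensions of holomorphic jets along submanifolds*, J. Math. Pures Appl. (2024).
- [GS] H. Gillet, C. Soulé, *An arithmetic Riemann–Roch theorem*, Invent. Math. 110 (1992).
- [HS] C. Huneke, I. Swanson, *Integral Closure of Ideals, Rings, and Modules*, Cambridge University Press, 2006.
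- [K] K. Köhler, *Asymptotics of holomorphic torsion on orbifolds and an equivariant arithmetic Hilbert–Samuel theorem*, arXiv:2609.02192.
- [Li] C. Liu, *Uniform lower bound of arithmetic Hilbert–Samuel function of hypersurfaces*, arXiv:2410.12821.
- [MM] X. Ma, G. Marinescu, *Holomorphic Morse Inequalities and Bergman Kernels*, Progr. Math. 254, 2007.
- [MS] G. Marinescu, N. Savale, *Geometric quantization results for semi-positive line bundles on a Riemann surface*, arXiv:2310.14372.
- [R1] H. Randriambololona, *Métriques de sous-quotient et théorème de Hilbert–Samuel arithmétique pour les faisceaux cohérents*, J. reine angew. Math. 590 (2006).
- [R2] H. Randriambololona, *Hauteurs des sous-schémas de dimension nulle de l'espace projectif*, Ann. Inst. Fourier 53 (2003).
- [S] Z. Šidák, *Rectangular confidence regions for the means of multivariate normal distributions*, J. Amer. Statist. Assoc. 62 (1967).
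- [Z] S. Zhang, *Positive line bundles on arithmetic varieties*, J. Amer. Math. Soc. 8 (1995).
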